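\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\begin{document}
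\title{The essential skeleton of a family of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to T$ be a smooth projective family of varieties of non-negative Kodaira dimension over a paracompact Berkovich space, defined over any complete non-archimedean field of residue characteristic zero. We prove that the essential skeleta of the fibers form a closed subspace of $X$, and that $X$ has a fiberwise strong deformation retraction onto this subspace. The same holds when the residue characteristic exceeds a bound that depends only on the ambient projective space and the Hilbert polynomial. This extends a theorem of Nicaise and Xu on a single variety over $k((t))$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a complete non-archimedean field and let $Y$ be a smooth, projective and geometrically connected $K$-variety. A non-zero pluricanonical form on $Y$ has a norm at every point of the Berkovich space $Y^{\an}$. The loci where these norms are maximal sweep out the \emph{essential skeleton} $\Sk(Y)$. It was introduced by Musta\c{t}\u{a} and Nicaise \cite{MN} for discretely valued $K$, following Kontsevich and Soibelman \cite{KS}. Temkin \cite{Te} defined the norms over arbitrary fields, and proved that the maximality loci are piecewise linear in residue characteristic zero.

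Suppose that $K=k((t))$, with $k$ of characteristic zero, and that $K_Y$ is semi-ample. Nicaise and Xu \cite[\S3.3]{NX} proved that $\Sk(Y)$ is the skeleton of a good minimal $dlt$-model and a strong deformation retract of $Y^{\an}$. They assumed that $Y$ is defined over a curve. This condition was removed in \cite{KNX}, and Brown and Mazzon \cite{BM} extended the comparison with minimal models to pairs. Good minimal models have recently been shown to exist for all non-uniruled varieties in characteristic zero (\cite{OAI}; see also \cite[1.1]{HJL}). With that input, the existing arguments over $k((t))$ adapt to non-negative Kodaira dimension.

These results concern one variety over a discretely valued field. In a moduli problem, one would like the skeleta and the retractions to vary continuously. The residue fields of an analytic parameter space are usually not discretely valued, so even the individual fibers are then not covered. Berkovich \cite{Be99} constructed compatible retractions for polystable fibrations. For general morphisms, the methods of Hrushovski and Loeser \cite{HL} give compatible retractions over the members of a constructible partition of the base, and globally for relative curves over a smooth curve \cite{We}. The skeleta in these constructions depend on choices.

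Our main result, Theorem \ref{thm:main}, is the following. Let $K$ be any complete non-archimedean field, $T$ a paracompact $K$-analytic space, and $X\subset \PP^r_T$ a smooth family of varieties of non-negative Kodaira dimension with Hilbert polynomial $h$. Assume that the residue characteristic of $K$ is zero, or larger than a constant depending only on $r$ and $h$. Then
$$\Sk(X/T)=\bigcup_{t\in T}\Sk(X_t)$$
\emph{is closed in $X$, and there is a strong deformation retraction of $X$ onto $\Sk(X/T)$ that commutes with the projection to $T$.} The geometric fibers of $\Sk(X/T)$ are compact polyhedra, namely skeleta of good minimal models. The base may be singular. It need not be partitioned or modified, and no formal model is assumed to exist. Taking for $T$ a point, we obtain the theorem of Nicaise and Xu over fields with arbitrary value group, including fields of large positive residue characteristic. The results of \cite{OAI,HJL} are used only to deduce Theorem \ref{thm:main} from Theorem \ref{thm:general}, in which good minimal models of the fibers in characteristic zero are a hypothesis.

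The theorem is not a formal consequence of the case of a point. Consider the rectangles $[0,1]\times[0,\varepsilon]$, for $\varepsilon\geq 0$. Each collapses onto the union of its horizontal sides and its left side, but no choice of retractions is continuous at $\varepsilon=0$. In Section \ref{sec:mmp} we show that this does not happen in the Minimal Model Program (MMP) over a base of any dimension. The collapses of de Fernex, Koll\'ar and Xu \cite{dFKX} can be replaced by a flow, whose direction is the vector of intersection numbers of the boundary components with the extremal ray. Section \ref{sec:ess} turns this into a retraction over a dense Zariski open subset of the base. In Section \ref{sec:base} we construct maps between nearby fibers that identify their essential skeleta. They extend the retraction from a stratum of the base to an analytic neighbourhood, and a partition of unity then finishes the proof.

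One would like to have the theorem in every residue characteristic. We do not prove this. Our argument uses toroidalization and the MMP in characteristic zero, and it does not make the set of excluded primes explicit.

\subsection*{Terminology and conventions}
We follow \cite{KM} for the MMP and \cite{Be90,Be93} for analytic spaces. A non-archimedean field is complete for a real, possibly trivial, absolute value. The letter $F$ always denotes an algebraically closed, non-trivially valued one, with valuation ring $F^\circ$ and residue field $\widetilde F$. Paracompact spaces are Hausdorff. A point of $Y^{\an}$ is \emph{birational} if it lies over the generic point of $Y$.

Let $X\to S$ be a morphism of schemes of finite type over $\Z$, and let $T$ be a $K$-analytic space. A morphism $T\to S$ means a morphism $T\to S_K^{\an}$, and $X_T$ is the pullback of $X_K^{\an}$. We often define maps on the fibers over all $F$-points of $T$, for all $F\supset K$. We call such maps \emph{natural} if they commute with the projections attached to isometric embeddings $F\to F'$. Natural maps descend to maps of sets on $X_T$, because two extensions of a non-archimedean field embed in a third.

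\section{Minimal models over a base of arbitrary dimension}\label{sec:mmp}

\subsection{Toroidal models}
\sss\label{sss:setup} In Sections \ref{sec:mmp} and \ref{sec:ess}, $S$ is an integral scheme, flat and of finite type over $\Z$, and $X\to S$ is smooth and projective with geometrically connected fibers of dimension $n\geq 1$. We assume that the geometric generic fiber has a good minimal model. Until \eqref{sss:spread} we work over $\Q$.

By \cite[1.1]{ADK}, the morphism $X_\Q\to S_\Q$ is birational to a toroidal morphism $f:\cX\to B$ of smooth projective strict toroidal embeddings. Over the generic point of $B$, the map $\cX\dashrightarrow X$ is a morphism, and an open immersion on the complement $\cX^\circ$ of the boundary. We perform the projective subdivisions of \cite[\S4]{AK}, followed by a projective triangulation without new rays. These do not change the generic fiber. Now $f$ is equidimensional, $B$ is smooth with strict normal crossings boundary $\partial B$, and the cones of $\cX$ are simplicial. In particular, $\cX$ is $\Q$-factorial.

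Let $E_i$, $i\in I$, be the boundary components of $\cX$. We call $E_i$ \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise. The sum of the vertical components is $D=f^{-1}(\partial B)_{\mathrm{red}}$. A \emph{stratum} is an irreducible component of an intersection of some of the $E_i$, the empty intersection being $\cX$. For a stratum $Z$ we set $J(Z)=\{i\mid Z\subset E_i\}$, and we write $Z^\circ$ for the complement of the smaller strata. We call $Z$ vertical if it lies in no horizontal component.

\sss\label{sss:chart} Let $b\in B$ be a closed point, and let $t_1,\ldots,t_k$ be local equations for the components of $\partial B$ through $b$. Extract $e$-th roots $t'_j$ of the $t_j$, with $e$ divisible by all multiplicities of $f^*\partial B$. Let $B'$ be a connected affine \'etale neighbourhood of the point above $b$. A prime will denote normalized base change to $B'$. We keep the name $E_i$ for the pullback of this $\Q$-Cartier divisor, and define strata of $\cX'$ as before.

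The morphism $\cX'\to B'$ is toroidal and equidimensional with reduced fibers \cite[\S5]{AK}. So is the morphism from a stratum to its image, whose Stein factorization is therefore \'etale. We take $B'$ so small that these \'etale covers split and that all intersections of the divisors $t'_j=0$ are irreducible. Over the open stratum of its image, the fibers of a stratum are normal. This gives the first of the following properties.
\begin{itemize}
\item[(C1)] For every stratum $Z$ of $\cX'$, the scheme $Z^\circ$ maps smoothly, with geometrically irreducible fibers, onto the locus in $B'$ where precisely a given subset of the $t'_j$ vanishes.
\item[(C2)] Let $Q\subset P$ be the characteristic monoids of $B'$ and $\cX'$ along $f(Z^\circ)$ and $Z^\circ$. Then $P^{\mathrm{gp}}=Q^{\mathrm{gp}}\oplus\Z^d$ for some $d$. Every point of $Z^\circ$ has a Zariski neighbourhood $\cU$ with an \'etale morphism
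$$\cU\to \big(B'\times_{\Spec\Z[Q]}\Spec\Z[P]\big)\times\G_m^{n-d}$$
that respects the boundaries, such that $Z^\circ\cap\cU$ is the locus where $P\setminus\{0\}$ vanishes.
\end{itemize}
Property (C2) is the usual local form of a log smooth morphism \cite[\S3]{Ka}. The quotient $P^{\mathrm{gp}}/Q^{\mathrm{gp}}$ is free because the fibers are reduced. We call $B'$ a \emph{chart}, and we fix finitely many charts whose images cover $B$.

Let $\Sigma$ be the cone complex of $\cX'$. Since it is simplicial, its points are the pairs $(Z,a)$, where $Z$ is a stratum and $a\in\R_{\geq0}^I$ has support $J(Z)$. Here $a_i$ is the value on the divisor $E_i$. The morphism $f$ induces a map $\pi:\Sigma\to\R_{\geq 0}^k$. If $\mathrm{div}(t_j)=\sum_i m_{ji}E_i$, then
$$\pi(Z,a)_j=\frac1e\sum_i m_{ji}a_i.$$

\subsection{Strata and the Minimal Model Program}
\sss For small rational $\varepsilon>0$, the pair $(\cX,D-\varepsilon f^*\partial B)$ is $klt$, and its geometric generic fiber has a good minimal model. By \cite[2.12 and 2.9]{HX}, such a pair has a good minimal model over $B$, and the MMP with scaling of an ample divisor terminates. We obtain a $(K_\cX+D)$-MMP
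$$\cX=\cX_0\dashrightarrow\cX_1\dashrightarrow\cdots\dashrightarrow\cX_\ell=\cY$$
over $B$, with $K_\cY+D_\cY$ semi-ample over $B$. As in \cite{NX} and \cite[\S31]{dFKX}, we run it over the given non-closed field. This is harmless: termination with scaling and semi-ampleness are governed by finite generation of an adjoint ring \cite{CL}, which is insensitive to field extensions.

Let $\cW\subset\cX$ be the open set of points that never enter the exceptional locus of a contraction. It is also open in $\cY$, with complement of codimension at least two. A stratum of $\cX$ or $\cX'$ is \emph{essential} if it is vertical and meets $\cW$ or $\cW'$, respectively.

Write the $l$-th step as $\cX_l\xrightarrow{\phi}\cV\xleftarrow{\phi^+}\cX_{l+1}$, where $\phi^+$ is the identity if $\phi$ is divisorial. We use the same letters for divisors and their pushforwards. Let $R$ be the extremal ray. For vertical $E_i$, put
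$$u_i=-\frac{E_i\cdot R}{(K_{\cX_l}+D)\cdot R},$$
so that $E_i+u_i(K_{\cX_l}+D)$ is the pullback of a $\Q$-Cartier divisor on $\cV$. Put $u_i=0$ for horizontal $E_i$. Let $I^+$ and $I^-$ be the sets of indices where $u_i$ is positive and negative. Divisors from $B$ are trivial on $R$, so
\begin{equation}\label{eq:balance}
\sum_i m_{ji}u_i=0\quad\text{for all }j.
\end{equation}

\sss\label{sss:centers} Fix a chart $B'$. To study special fibers, we add divisors from the base to the boundary, as in \cite{HMX}. After shrinking $B'$, let $H_1,\ldots,H_c$ (with $c\geq 0$) be smooth divisors that, together with the boundary of $B'$, have strict normal crossings. In this paragraph and the next two statements, the list of divisors $E_i$ consists of the vertical boundary divisors and the $f^*H_j$. For the latter we set $u_i=0$. Let $\Theta_l$ be the reduced divisor on $\cX'_l$ supported on their union, and let $E_J$ be the intersection of the supports of the $E_i$ with $i\in J$. A \emph{center} of $\cX'_l$ is a log canonical center of $(\cX'_l,\Theta_l)$, or $\cX'_l$ itself.

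The pair $(\cX',\Theta_0)$ is log canonical. Since the cones are simplicial, its centers are the components of the $E_J$. Up to a divisor from $B'$, the divisor $K_{\cX'_l}+\Theta_l$ is the pullback of $K_{\cX_l}+D$. Keep the names $\phi,\phi^+$ for the base changes, and let $\Gamma\subset\cV'$ be the locus over which $\phi$ is not an isomorphism. Then $\phi^{-1}(\Gamma)$ is the inverse image of the exceptional locus in $\cX_l$, because $B'\to B$ is \'etale locally a Galois cover. A center contained in $\phi^{-1}(\Gamma)$ is called \emph{lost}.

By \cite[3.38]{KM}, discrepancies do not decrease in this step, and they strictly increase for divisors lying over $\Gamma$. So all the pairs are log canonical, and the centers of $\cX'_{l+1}$ are the transforms of the centers of $\cX'_l$ that are not lost. In particular, $\cX'_l\dashrightarrow\cX'$ is an isomorphism at the generic point of each center. An intersection of centers is a union of centers \cite[9.1]{Fu}. Looking at their generic points, we see that on every $\cX'_l$ the irreducible components of $E_J$ are pairwise disjoint, and that they are the centers $Z$ with $J(Z)=J$.

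The next lemma refines the analysis in the proof of \cite[Theorem 19]{dFKX}.

\begin{lemma}\label{lem:lost}
Let $Z$ be a lost center of $\cX'_l$.
\begin{enumerate}
\item We have $I^-\subset J(Z)$, and the component $W$ of $E_{I^-}$ containing $Z$ is lost. In particular, $I^-$ is not empty.
\item The intersection $Z^\sharp=Z\cap E_{I^+}$ is non-empty and irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Xi$ be a union of centers. Since $-(K_{\cX'_l}+\Theta_l)$ is $\phi$-ample, the Ambro--Fujino vanishing theorem \cite[11.1]{Fu} gives $R^1\phi_*\mathcal I_\Xi=0$. Thus $\cO_{\cV'}\to\phi_*\cO_\Xi$ is surjective, and $\Xi$ meets each fiber of $\phi$ in a connected set.

Let $y\in\phi(Z)$. The fiber $\Phi=\phi^{-1}(y)$ is connected and of positive dimension. So it is contained in $E_i$ for $i\in I^-$, and it meets $E_i$ for $i\in I^+$. The first fact gives $I^-\subset J(Z)$. For $i\in I^+$, the connectedness of $(Z\cup E_i)\cap\Phi$ shows that $Z\cap E_i$ meets $\Phi$. Hence $Z\cap E_i\to\phi(Z)$ is surjective with connected fibers. It follows that $Z\cap E_i$ is connected, and therefore a single lost center. Repeating the argument proves (2).

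Suppose that $W$ is not lost. Its transform on $\cX'_{l+1}$ has the same image in $\cV'$, so it meets $\Phi^+=(\phi^+)^{-1}(y)$. Let $j\in J(Z)\setminus I^-$. On $\cX'_l$, the divisor $E_j$ is $\phi$-nef and its components are disjoint. By the negativity lemma \cite[3.39]{KM}, none of them is exceptional. So $E_j$ meets $\Phi^+$ on $\cX'_{l+1}$. On that model, $-E_j$ is numerically equivalent over $\cV'$ to $u_j(K_{\cX'_{l+1}}+\Theta_{l+1})$, which is $\phi^+$-nef. By the same lemma, $E_j$ contains $\Phi^+$.

Thus some component of $E_{J(Z)}$ on $\cX'_{l+1}$ meets $\Phi^+$. It is the transform of a component $Z_1$ of $E_{J(Z)}$ on $\cX'_l$ that is not lost, and $y\in\phi(Z_1)$. Then $Z$ and $Z_1$ are disjoint and both meet $\Phi$. This contradicts the connectedness of $(Z\cup Z_1)\cap\Phi$.
\end{proof}

\begin{cor}\label{cor:dense}
If $Z$ is an essential stratum of $\cX'$, then $\cW'\cap Z^\circ$ is dense in every fiber of $Z^\circ\to B'$. Moreover, $\cW$ is dense in every fiber of $\cY\to B$, so these fibers have dimension $n$.
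\end{cor}
\begin{proof}
By constructibility, it suffices to consider the fibers over a closed point $b'$ of a chart. Choose the $H_j$ such that, together with the boundary components through $b'$, they cut out $b'$.

Assume that $b'\in f(Z^\circ)$. The fiber $Z_{b'}=Z\cap\bigcap_j f^*H_j$ is a center. Suppose that it is lost at some step. No $f^*H_j$ is indexed by $I^-$, so the lost center $W$ of Lemma \ref{lem:lost} contains the transform of $Z$. This is impossible, since $Z$ is essential. Hence $Z_{b'}$ meets $\cW'$.

The fiber of $\cY'$ over $b'$ is an intersection of unions of centers. Its components are therefore centers, and they meet $\cW'$.
\end{proof}

\sss We now take $c=0$. Let $\Sigma_l\subset\Sigma$ be the subcomplex formed by the vertical strata that survive as centers of $\cX'_l$. Inclusions between these strata are the same on $\cX'$ and on $\cX'_l$. The cones of $\Sigma_\ell$ correspond to the essential strata.

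\begin{prop}\label{prop:flow}
Each complex in the chain $\Sigma\supset\Sigma_0\supset\cdots\supset\Sigma_\ell$ has a strong deformation retraction onto the next one that commutes with $\pi$. The track of $(Z,a)$ is the only path in the larger complex that starts at $(Z,a)$ and lifts a certain parametrized segment in $\R^I$. This segment depends only on $a$ and on the image of $Z$ in $\cX$.
\end{prop}
\begin{proof}
To retract $\Sigma$ onto $\Sigma_0$, multiply the horizontal coordinates by $1-\lambda$, for $\lambda\in[0,1]$. The support is constant for $\lambda<1$, so the lift is unique.

On $\Sigma_l$, put $\tau(Z,a)=\min_{i\in I^-}a_i/|u_i|$ if $Z$ is lost at the $l$-th step, and $\tau(Z,a)=0$ otherwise. We use the segment
$$\lambda\mapsto a+\lambda\,\tau(Z,a)\,u,\qquad \lambda\in[0,1].$$
If $Z$ is lost, we lift it to the closed cone of $Z^\sharp$. It lies in a fiber of $\pi$ by \eqref{eq:balance}. At $\lambda=1$, a coordinate indexed by $I^-$ vanishes, so the endpoint is in $\Sigma_{l+1}$ by Lemma \ref{lem:lost}. Points of $\Sigma_{l+1}$ do not move.

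We check continuity on the closed cone of a lost center $Z$. Let $Z_1\supset Z$ define a face. If $I^-\subset J(Z_1)$, then $Z_1$ lies in the center $W$ of Lemma \ref{lem:lost}. So $Z_1$ is lost, and $Z_1^\sharp\supset Z^\sharp$. Otherwise $Z_1$ is not lost, and $\min_{i\in I^-}a_i/|u_i|$ vanishes on its cone. Thus the homotopy is given by one continuous formula on the whole closed cone.

Finally we prove uniqueness. A constant segment has only constant lifts, because $\Sigma\to\R^I$ has finite fibers. If $Z$ is lost, the segment has support $J(Z)\cup I^+$ for $0<\lambda<1$. On that interval a lift stays in a single open cone, whose closure contains $(Z,a)$. The corresponding center is a component of $Z\cap E_{I^+}$, so it is $Z^\sharp$.
\end{proof}

\subsection{Pluricanonical forms and spreading out}
\sss\label{sss:forms} Let $\omega_{\log}$ be the line bundle of relative logarithmic $n$-forms on $\cX/B$. Its divisor is $K_\cX+\sum_{i\in I}E_i-f^*(K_B+\partial B)$. Choose $m>0$ such that
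$$\cL=\cO_\cY\big(m(K_\cY+D_\cY-f^*(K_B+\partial B))\big)$$
is invertible and relatively generated. Over each member of a finite affine cover of $B$, fix finitely many generators $\theta_j$.

Since discrepancies do not decrease, the $\theta_j$ are regular sections of $\omega_{\log}^{\otimes m}$ on $\cX$ that vanish on the horizontal components. They also vanish on every vertical stratum that is not essential, because a log canonical place above such a stratum has positive log discrepancy on $(\cY,D_\cY)$. At the points of $\cW$ outside the horizontal components, they generate $\omega_{\log}^{\otimes m}$.

\sss\label{sss:spread} Cover $\cX$ by finitely many affine open sets $\Spec A$, each lying over an affine open subset of $B$, that carry \emph{logarithmic coordinates}. These are sections $w_1,\ldots,w_n$ of the log structure such that the $d\log w_i$ form a basis of the relative logarithmic $1$-forms.

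We now spread out to $\Z[1/N]$, for a suitable $N>0$, the following finite collection of data: $\cX$, $\cY$, $\cW$, $B$, $\cL$, the $\theta_j$, the logarithmic coordinates, the morphisms $\cX'\to B'$, all strata, and finitely many of the morphisms in (C2) covering each $Z^\circ$. We keep the notation. By constructibility, we can choose $N$ so that the following statements hold.
\begin{itemize}
\item The schemes $\cX$, $\cY$ and $B$ are projective over $\Z[1/N]$, and $f$ is log smooth. The charts are flat and quasi-finite over $B$ and cover it. The cone complexes are unchanged.
\item Properties (C1) and (C2), Corollary \ref{cor:dense} and \eqref{sss:forms} remain valid.
\item There is a common dense open subscheme $U$ of $S$ and $B\setminus\partial B$, smooth over $\Z[1/N]$, such that $\cX_U\to U$ is smooth and $\cX_U\to X_U$ is a morphism restricting to an open immersion on $\cX^\circ_U$. For every geometric point $s$ of $U$, the fiber $\cY_s$ is normal, and $\cY_s\setminus\cW_s$ has codimension at least two.
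\item Every prime not dividing $N$ exceeds the degrees of the \'etale maps to $\G_m^n$ that the logarithmic coordinates define on open subsets of the fibers $\cX_s^\circ$.
\end{itemize}
Proposition \ref{prop:flow} is a statement about cone complexes, so it is not affected. No MMP in positive characteristic will be needed.

\section{The essential skeleton}\label{sec:ess}

\subsection{Reminders on the K\"ahler seminorm}
\sss\label{sss:def} Let $Y$ be a smooth $F$-variety of dimension $n$, and let $x\in Y^{\an}$. The \emph{K\"ahler seminorm} \cite{Te} on $\Omega^1_{\cH(x)/F}$ is the largest non-archimedean seminorm with $\|dg\|\leq|g|$ for all $g$. Its $n$-th exterior power is the largest one with $\|dg_1\wedge\cdots\wedge dg_n\|\leq|g_1\cdots g_n|$. It assigns a number $\|\omega\|_x$ to each pluricanonical form $\omega$, and this number is zero unless $x$ is birational.

If $Y$ is proper and $\omega\neq0$, we write $\Sk(Y,\omega)$ for the locus where $\|\omega\|$ is maximal. The essential skeleton $\Sk(Y)$ is the union of these loci. For $Y$ over an arbitrary non-archimedean field, we define $\Sk(Y)$ as the image of $\Sk(Y_F)$. We will see in \eqref{sss:compare} that, for our varieties, this does not depend on $F$ and extends the definition used in \cite{NX}.

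A point $y$ of $\G_m^{n,\an}$ is a \emph{Gauss point} if $|\sum c_\alpha z^\alpha(y)|=\max|c_\alpha z^\alpha(y)|$ for all polynomials. We write $dz$ and $d\log z$ for the wedge products of the $dz_i$ and of the $dz_i/z_i$. The following facts belong to the theory in \cite{Te}; we include a proof.

\begin{lemma}\label{lem:kahler}
Let $z:Y\to\A^n_F$ be \'etale, let $x\in Y^{\an}$ and put $y=z(x)$. Assume that $\cH(x)/\cH(y)$ is tamely ramified, as is the case if the residue characteristic is zero or exceeds the degree of $z$.
\begin{enumerate}
\item We have $\|dz\|_x=\|dz\|_y$.
\item If $y\in\G_m^{n,\an}$, then $\|d\log z\|_x\leq1$, with equality if and only if $y$ is a Gauss point.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A tame extension is a tower of extensions $L=L_0(v)$ that have an orthogonal basis of powers of $v$ and are of one of two types. Either $v$ is a unit whose minimal polynomial has separable reduction, or $v^e\in L_0$ with $|e|=1$. In both cases, differentiating the equation of $v$ gives $\|dv\|\leq|v|$ for the tensor product seminorm on $\Omega^1_{L/F}=\Omega^1_{L_0/F}\otimes L$. By orthogonality, $\|dg\|\leq|g|$ for all $g\in L$. So this seminorm is the K\"ahler seminorm of $L$. Now take exterior powers.

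(2) We may assume that $x=y$. The inequality holds by definition. At a Gauss point, the derivations $z_i\partial/\partial z_i$ have norm at most one, and pairing with them gives equality.

If $y$ is not a Gauss point, choose $g=\sum c_\alpha z^\alpha$ of minimal degree such that $|g(y)|<\mu:=\max|c_\alpha z^\alpha(y)|$. We may assume that all its terms have absolute value $\mu$. Some exponent $\alpha_i$ that occurs is non-zero in $\widetilde F$. Otherwise the residue characteristic would be $p>0$, and $\sum c_\alpha^{1/p}z^{\alpha/p}$ would contradict minimality. Applying minimality to $\partial g/\partial z_i$, we get $|z_i\,\partial g/\partial z_i(y)|=\mu$. Replacing the $i$-th factor of $d\log z$ by $dg$ then gives $\mu\|d\log z\|_y\leq|g(y)|<\mu$.
\end{proof}

\subsection{Retraction to the skeleton of a toroidal model}
\sss For the rest of this section we use the notation of \eqref{sss:spread}, and all fields satisfy $|N|=1$. A point $s\in U(F)$ extends to an $F^\circ$-point of $B$. Every $x\in\cX_s^{\an}$ has a \emph{reduction} in $\cX$, the image of the closed point of $\Spec\cH(x)^\circ$. Let $w$ be logarithmic coordinates at this reduction. The form $d\log w$ generates $\omega_{\log}$, so $\|d\log w\|_x$ does not depend on $w$. We set
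$$\Sk(\cX_s)=\{x\in(\cX_s^\circ)^{\an}\mid \|d\log w\|_x=1\}.$$
By Lemma \ref{lem:kahler}, the condition says that $w(x)$ is a Gauss point. For an analytic space $T\to U$, let $\Sk(\cX/T)\subset\cX^\circ_T$ be the union of the images of these sets.

The lifting property of log \'etale morphisms \cite[\S3]{Ka} gives a homomorphism of $\cO_B$-algebras
$$\delta:A\to A[[\xi_1,\ldots,\xi_n]],\qquad \delta(g)=\sum_\alpha\delta_\alpha(g)\xi^\alpha,$$
with $\delta_0(g)=g$ and $\delta(w_i)=w_i(1+\xi_i)$. It describes the logarithmic formal neighbourhood of the diagonal. A change of coordinates alters it by a continuous $A$-automorphism of $A[[\xi]]$ that preserves the ideal $(\xi)$. The homotopy below is a relative form of the torus actions of Berkovich \cite{Be99} and Thuillier \cite{Th}.

\begin{prop}\label{prop:toroidal}
For every analytic space $T\to U$, there is a strong deformation retraction of $\cX^\circ_T$ onto $\Sk(\cX/T)$ over $T$. Moreover, if $x\in\Sk(\cX_s)$ reduces into $\Spec A$, then
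\begin{equation}\label{eq:taylor}
|\delta_\alpha(g)(x)|\leq|g(x)|\quad\text{for all $\alpha$ and all }g\in F(X_s).
\end{equation}
\end{prop}
\begin{proof}
For $x$ reducing into $\Spec A$ and $\rho\in[0,1]$, define $x_\rho$ by
$$|g(x_\rho)|=\sup_\alpha\rho^{|\alpha|}|\delta_\alpha(g)(x)|.$$
The points reducing into the various $\Spec A$ form a finite closed cover. To check continuity, we may therefore assume that $T$ is affinoid and reduces into the corresponding affine open subset of $B$, and that $g=\sum a_jc_j$ with $a_j\in A$ and $c_j\in\cO(T)$. As $A$ is noetherian, the $A$-module spanned by the vectors $(\delta_\alpha(a_j))_j$ is generated by those with $|\alpha|\leq d$, for some $d$. Elements of $A$ have absolute value at most one at $x$. So the supremum is a maximum over $|\alpha|\leq d$, and it is continuous in $(\rho,x)$.

The seminorm is multiplicative for $\rho<1$, being induced by a Gauss norm, and for $\rho=1$ by continuity. It defines a point that reduces into $\Spec A$. This point lies in $\cX^\circ_T$ because $|g(x_\rho)|\geq|g(x)|$. The construction is natural, and compatible with localization and with changes of coordinates. Clearly $x_0=x$.

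For a polynomial $g=\sum c_\beta w^\beta$ over $F$, the formula gives $|g(x_1)|=\max|c_\beta w^\beta(x)|$. Thus $x_1\in\Sk(\cX_s)$. If $x\in\Sk(\cX_s)$, then $|g(x)|\leq|g(x_\rho)|\leq|g(x_1)|=|g(x)|$, so that $w(x_\rho)$ is constant. Since $w$ has finite fibers, $x_\rho=x$. The equality $x_1=x$ says that $\delta(g)(x)\in g(x)\big(1+(\xi)\cH(x)^\circ[[\xi]]\big)$ for regular $g$. This property passes to quotients, which proves \eqref{eq:taylor}.
\end{proof}

\sss Every $F^\circ$-point of $B$ lifts to an $F^\circ$-point of some chart, because the charts form a flat quasi-finite cover and $F^\circ$ is henselian with algebraically closed fraction field. Choose such a lift $s'$ of $s$, and put $\trop(s')=(-\log|t'_j(s')|)_j$. We have the usual continuous tropicalization map
$$\trop:(\cX^\circ_s)^{\an}\to\Sigma,\qquad x\mapsto\big(Z,(v_x(E_i))_{i\in I}\big).$$
Here $Z^\circ$ contains the reduction of $x$ in $\cX'$, and $v_x(E_i)$ is minus the logarithm of the absolute value of a local equation, extended linearly to $\Q$-Cartier divisors.

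\begin{prop}\label{prop:poly}
The map $\trop$ induces a bijection $\Sk(\cX_s)\to\pi^{-1}(\trop(s'))$. The point corresponding to $(Z,a)$ reduces to the generic point of a fiber of $Z^\circ\to B'$.
\end{prop}
\begin{proof}
Fix $(Z,a)$ above $\trop(s')$. By (C1), the fiber $Z^\circ_{\widetilde F}$ over the reduction of $s'$ is non-empty and irreducible. Take any $\cU$ as in (C2) that meets it. A basis of $\Z^d$ and the coordinates on $\G_m^{n-d}$ give functions $z_1,\ldots,z_n$ such that $d\log z$ generates the pullback of $\omega_{\log}$. The morphism in (C2) is \'etale, so $\cH(x)/\cH(z(x))$ is unramified whenever $x$ reduces into $\cU$. By Lemma \ref{lem:kahler}, such a point lies in $\Sk(\cX_s)\cap\trop^{-1}(Z,a)$ if and only if $z(x)$ is a specific Gauss point $\zeta$. Its first $d$ radii are prescribed by $a$, and the others equal one.

The point $\zeta$ reduces to the generic point of the closed orbit $\G_{m,\widetilde F}^{n-d}$. The residue field of $\cH(\zeta)$ is purely transcendental over the function field $k_0$ of this orbit. By Hensel's lemma, the points above $\zeta$ that reduce into $\cU$ correspond to the points of the spectrum of
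$$\widetilde F(Z^\circ_{\widetilde F})\otimes_{k_0}\widetilde{\cH(\zeta)}.$$
This ring is a field, so there is exactly one such point. It reduces to the generic point of $Z^\circ_{\widetilde F}$, which belongs to every admissible $\cU$. Hence it does not depend on $\cU$.
\end{proof}

\subsection{The skeleton of a good minimal model}
\sss\label{sss:minsk} We define the skeleton $\Sk(\cY_s)$ of the good minimal model $\cY$ at $s$ as the set of points of $\Sk(\cX_s)$ that reduce into $Z^\circ$ for some essential stratum $Z$. By Proposition \ref{prop:poly} and Corollary \ref{cor:dense}, all these points reduce into the open subset $\cW$ of $\cY$. The map $\trop$ identifies $\Sk(\cY_s)$ with the compact polyhedron $\Sigma_\ell\cap\pi^{-1}(\trop(s'))$. We define $\Sk(\cY/T)\subset\Sk(\cX/T)$ accordingly.

Under an extension $F\to F'$, Gauss points project to Gauss points. By Proposition \ref{prop:poly}, the projection is therefore a bijection on $\Sk(\cX_s)$ and on $\Sk(\cY_s)$.

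\begin{theorem}\label{thm:generic}
For every analytic space $T\to U$, there is a strong deformation retraction of $\cX^\circ_T$ onto $\Sk(\cY/T)$ over $T$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:toroidal}, the set $\Sk(\cX/T)$ is closed in $\cX_T^\circ$, and it suffices to retract it. Suppose first that $T$ is affinoid. For a chart $B'$, let $T'$ be the compact space of lifts of points of $T$ to integral points of $B'$. It is the fiber product, over $B_K^{\an}$, of $T$ and the generic fiber of the formal completion of $B'_{K^\circ}$.

The map $\cX^\circ_{T'}\to T'\times\Sigma$ is proper, because bounding the $v_x(E_i)$ defines a closed subset of the compact space $\cX_{T'}$. By Proposition \ref{prop:poly}, it restricts to a homeomorphism
$$\Sk(\cX/T')\to T'\times_{\R^k}\Sigma.$$
So Proposition \ref{prop:flow} gives a sequence of deformation retractions over $T'$, from $\Sk(\cX/T')$ to $\Sk(\cY/T')$.

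The coordinates $v_x(E_i)$, the subsets corresponding to the $\Sigma_l$, and the segments in Proposition \ref{prop:flow} are all defined on $\cX$. By the uniqueness of the lifted paths, the homotopy on $\Sk(\cX_s)$ depends neither on the chart nor on $s'$. It is therefore natural, and defines a map on $[0,1]\times\Sk(\cX/T)$ for every $T$. For affinoid $T$ this map is continuous, because $\coprod\Sk(\cX/T')\to\Sk(\cX/T)$ is a proper surjection. In general, every point of $T$ has a neighbourhood that is a finite union of affinoid domains.
\end{proof}

\subsection{Kontsevich--Soibelman skeleta}
The next proof follows the maximum principle argument of \cite[\S3.3]{NX}. Corollary \ref{cor:dense} is what makes it available at every $s$.

\begin{theorem}\label{thm:ess}
Let $s\in U(F)$, and let $\theta_j$ be the generators of $\cL$ over an affine neighbourhood of the reduction of $s$. Then
$$\Sk(X_s)=\Sk(\cY_s)=\bigcup_j\Sk(X_s,\theta_j),$$
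where forms that vanish identically on $X_s$ are omitted. The seminorm of every pluricanonical form on $X_s$ attains its maximum.
\end{theorem}
\begin{proof}
The $\theta_j$ restrict to regular forms on $\cX_s$, and hence on $X_s$. For a birational point $x$, put
$$\mu(x)=\max_j\|\theta_j\|_x=\max_j\big|(\theta_j/(d\log w)^m)(x)\big|\cdot\|d\log w\|_x^m.$$
By \eqref{sss:forms} and \eqref{sss:minsk}, we have $\mu\leq1$, with equality exactly on $\Sk(\cY_s)$. Thus $\Sk(\cY_s)$ is contained in the union of the $\Sk(X_s,\theta_j)$.

Let $\omega$ be a non-zero pluricanonical form on $X_s$. After taking a power, we may assume that its degree is a multiple $mk$ of $m$. Its restriction to $\cW_s$ extends to a section of $\cL^k$ on $\cY_s$, by normality. Let $|\omega|_\cL$ be the norm of this section in the metric defined by the model $(\cY_{F^\circ},\cL^k)$. At birational points,
$$\|\omega\|=|\omega|_\cL\cdot\mu^k.$$
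It is now enough to show that $|\omega|_\cL$ attains its maximum on $\Sk(\cY_s)$. For then $\|\omega\|$ attains the same maximum, and only at points where $\mu=1$.

By the maximum principle \cite[2.4.4]{Be90}, the maximum of $|\omega|_\cL$ is attained at a point $y$ that reduces to an $n$-dimensional point of $\cY_{\widetilde F}$. By Corollary \ref{cor:dense}, this reduction lies in $\cW$. The reduction of $y$ in $\cX'_{\widetilde F}$ is then also $n$-dimensional, so it lies in an open stratum $Z^\circ$ with $d=0$ in (C2). The map $\pi$ is injective on the cone of $Z$, whereas it contracts horizontal rays. So $Z$ is vertical, and it is essential because it meets $\cW'$. The coordinates in (C2) have algebraically independent reductions at $y$, so they map $y$ to a Gauss point. Hence $y\in\Sk(\cY_s)$.
\end{proof}

\sss\label{sss:compare} By Theorem \ref{thm:ess} and \eqref{sss:minsk}, the definition in \eqref{sss:def} does not depend on $F$ for the fibers of $X_U$. If $s\in U(K)$, the $\theta_j$ are defined over $K$, so forms over $K$ suffice to compute $\Sk(X_s)$. For $K=k((t))$ with $k$ of characteristic zero, the K\"ahler seminorm is invariant under passage to the completed algebraic closure, and minus its logarithm is the weight function up to normalization \cite[\S\S6 and 8]{Te}. In that case our skeleton is the one of \cite{MN,NX}.

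\section{Families over an arbitrary base}\label{sec:base}

\subsection{The skeleta of nearby fibers}
\sss\label{sss:hyp} We will show that the essential skeleton does not change under a small perturbation of the equations. For Calabi--Yau varieties over $k((t))$, a statement of this kind is proved in \cite[\S4.2]{NX}. We need it uniformly in families, together with maps between the ambient analytic spaces.

Let $S$ be an affine scheme of finite type over $\Z$. Let $X\subset\PP^r_S$ be a closed subscheme, smooth over $S$, with geometrically connected fibers of dimension $n$. We fix a non-archimedean field $K$ and an integer $m>0$, and assume the following.
\begin{itemize}
\item[(A1)] The scheme $S$ is covered by locally closed subschemes $U$ as in \eqref{sss:spread}. For each of them, $|N|=1$ in $K$, and the degree of the forms $\theta_j$ divides $m$.
\item[(A2)] There are sections $\omega_j$ of $\omega_{X/S}^{\otimes m}$ that restrict to a basis of the space of $m$-pluricanonical forms on every fiber.
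\item[(A3)] The residue characteristic of $K$ is zero or exceeds the degree of the fibers in $\PP^r$.
\end{itemize}
By Theorem \ref{thm:ess}, the essential skeleton of each geometric fiber is computed by forms of degree $m$. Let $T$ be a compact $K$-analytic space with two morphisms $s_1,s_2:T\to S$, and let $X_1,X_2\to T$ be the two pullbacks of $X$.

\sss\label{sss:pieces} Fix generators of the ring $\cO(S)$, and equations for $X$ in each standard affine chart of $\PP^r_S$. Let $\Delta$ be a minor of size $r-n$ of the Jacobian matrix in one chart, and let $z=(z_1,\ldots,z_n)$ be the coordinates complementary to its columns. Where $\Delta\neq0$, the map $z$ is \'etale on the fibers, and we can write $\omega_j=g_j(dz)^m$.

The \emph{piece} of $X_i$ attached to $\Delta$ is the set of points in the closed unit polydisc of this chart at which no other minor of size $r-n$ has larger absolute value. The pieces form a finite compact cover of $X_i$. By smoothness, there is a constant $c>0$ such that $|\Delta|\geq c$ on each piece.

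We use the standard ultrametric on $\PP^r(F)$. Consider two $F$-points of $X_1\sqcup X_2$ above the same $F$-point of $T$. We call them \emph{$\rho$-close} if their distance in $\PP^r$ is at most $\rho$, and the values of the generators of $\cO(S)$ at these points differ by at most $\rho$. There are constants $M>1$ and $0<\rho_0\leq M^{-2}$ such that the following holds for every $F$-point $x$ of a piece and every $\rho\leq\rho_0$.
\begin{itemize}
\item[(B1)] We have $|g_j(x)|\leq M$. If $y$ is $\rho$-close to $x$, then $y$ lies in a piece attached to the same $\Delta$, and $|g_j(x)-g_j(y)|\leq M\rho$.
\item[(B2)] The map $z$ identifies the closed ball of radius $\rho$ around $x$ in its fiber with the closed polydisc of radius $\rho$ around $z(x)$. The Taylor coefficients of index $\alpha$ of the $r$ affine coordinates are bounded by $M^{|\alpha|}$.
\end{itemize}
For (B1), note that polynomials are Lipschitz on bounded sets, and that $g_j$ is a polynomial divided by a power of $\Delta$. For small $\rho_0$ every minor changes by less than $c$, so $\Delta$ remains maximal. Property (B2) is the implicit function theorem, whose constants depend only on $c$ and on a bound for the coefficients of the equations. By Cramer's rule and the maximality of $\Delta$, the first derivatives of the coordinates are bounded by one. Since $\rho\leq M^{-2}$, the graph over the polydisc therefore stays inside the ball.

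\sss\label{sss:infl} For $0\leq \rho\leq\rho_0$, let $\iota_\rho(x)$ be the maximal point of the ball in (B2). This is a version of the inflation homotopy of \cite{HL}. It is natural, so it defines maps $\iota_\rho:X_i\to X_i$ over $T$. The map $\iota_0$ is the identity, and for $\rho>0$ the values of $\iota_\rho$ are birational points of the fibers.

Let $g$ be a polynomial in the affine coordinates with coefficients in the ring of an affinoid domain of $T$, and let $g_\alpha$ be its Taylor coefficients with respect to $z$. On a piece,
$$|g(\iota_\rho(x))|=\max_\alpha\rho^{|\alpha|}|g_\alpha(x)|.$$
The terms are bounded by a constant times $(M\rho_0)^{|\alpha|}$, which tends to zero. So $\iota_\rho(x)$ is continuous in $(\rho,x)$.

\begin{lemma}\label{lem:bounds}
There are constants $\kappa>0$ and $0<\rho_1\leq\rho_0$ with the following property. Let $Y$ be the fiber of $X_1$ or $X_2$ over an $F$-point of $T$, and let $\omega=\sum c_j\omega_j$ with $c_j\in F$ and $\max|c_j|=1$. Let $x\in\Sk(Y,\omega)$, and write $\omega=g(dz)^m$ on a piece containing $x$. Then $|g(x)|\geq\kappa$, and $\iota_\rho(x)=x$ for all $\rho\leq\rho_1$.
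\end{lemma}
\begin{proof}
Choose a continuous metric on $\omega_{X_i/T}^{\otimes m}$. The supremum of the norm of $\sum c_j\omega_j$ on a fiber is a positive function on the compact analytic space of pairs $(t,(c_j))$ with $\max|c_j|=1$, by (A2). It is lower semi-continuous, because smooth morphisms are open \cite[3.7.4]{Be93}. So it has a positive lower bound. In $Y^{\an}$, the $F$-points are dense in each piece. Hence there is a uniform $\kappa_0>0$ such that some piece contains an $F$-point $y$ of $Y$ at which $|\omega/(dz)^m|\geq\kappa_0$. By Lemma \ref{lem:kahler}, we have $\|dz\|=\rho_0^n$ at $\iota_{\rho_0}(y)$. It follows that
$$\max\|\omega\|\geq\kappa:=\kappa_0\rho_0^{nm}.$$
At $x$ we have $|g|\leq M$ and $\|dz\|\leq1$. Therefore $|g(x)|\geq\kappa$ and $\|dz\|_x\geq\nu:=(\kappa/M)^{1/m}$.

Choose $\rho_1\leq\rho_0$ with $0<\rho_1<\nu^2$. By (A1) and Theorem \ref{thm:ess}, the point $x$ lies on the skeleton of a toroidal model. Let $w$ and $\delta$ be as in Proposition \ref{prop:toroidal}, and put $L=\cH(x)$. By \eqref{eq:taylor}, the series $\psi_i=\delta(z_i)(x)$ belong to $L^\circ[[\xi]]$. Moreover, for every polynomial $G$ over $F$, the function $G(\psi)$ has constant absolute value $|G(z(x))|$ on the open unit polydisc over $L$. So the image of $\psi$ projects to the single point $z(x)$ of $\A_F^{n,\an}$.

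The Jacobian determinant of $\psi$ at the origin is $(dz/d\log w)(x)$. Its absolute value is $\|dz\|_x\geq\nu$. By Newton's lemma, the image of $\psi$ contains the closed polydisc of radius $\rho$ around $\psi(0)$, for every $\rho<\nu^2$. Thus $z(\iota_\rho(x))=z(x)$ for $\rho\leq\rho_1$. As $z$ has finite fibers, the path $\rho\mapsto\iota_\rho(x)$ is constant.
\end{proof}

\begin{theorem}\label{thm:nearby}
Assume that $s_1$ and $s_2$ induce the same $\cH(t_0)$-point of $S$, for some $t_0\in T$. After replacing $T$ by a neighbourhood of $t_0$, there are continuous maps $p:X_1\to X_2$ and $q:X_2\to X_1$ over $T$ with the following properties.
\begin{enumerate}
\item Their values are birational points of the fibers.
\item They restrict to mutually inverse homeomorphisms between $\Sk(X_1/T)$ and $\Sk(X_2/T)$.
\item There is a homotopy over $T$ from the identity to $q\circ p$ that fixes $\Sk(X_1/T)$ pointwise.
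\end{enumerate}
\end{theorem}
\begin{proof}
Fix $0<\varepsilon<\min(\rho_1,\kappa/M)$. Shrink $T$ so that the two pullbacks of each generator of $\cO(S)$ differ by less than $\varepsilon$. Let $\Omega\subset X_1\times_TX_2$ be the open set where the distance in $\PP^r$ is less than $\varepsilon$. Its projections to $X_1$ and $X_2$ are open maps, and their images contain the fibers over $t_0$. Since the $X_i$ are proper over $T$, we can shrink $T$ so that both projections are surjective.

For an $F$-point $(x,y)$ of $\Omega$, put $p(x)=\iota_\varepsilon(y)$ and $q(y)=\iota_\varepsilon(x)$. By the ultrametric inequality, $p(x)$ depends only on $x$, and $q(y)$ only on $y$. These rules are natural, so they define maps satisfying (1). The maps are continuous, because $\iota_\varepsilon$ is continuous and the projections from $\Omega$ are open surjections. The ultrametric inequality also gives $q\circ p=\iota_\varepsilon$ and $p\circ q=\iota_\varepsilon$. By Lemma \ref{lem:bounds}, the maps $\iota_\rho$ with $0\leq\rho\leq\varepsilon$ provide the homotopy in (3).

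For (2), it remains to show that $p$ and $q$ preserve the skeleta. Let $Y_1,Y_2$ be the fibers over an $F$-point of $T$. Let $\omega^{(1)},\omega^{(2)}$ be the forms $\sum c_j\omega_j$ on these fibers, with the same coefficients and $\max|c_j|=1$. Take $x\in\Sk(Y_1,\omega^{(1)})$. Write $\omega^{(i)}=g^{(i)}(dz)^m$, using a piece that contains $x$. By (B2) and Lemma \ref{lem:bounds},
$$z(p(x))=z(\iota_\varepsilon(x))=z(x).$$
So $\|dz\|_{p(x)}=\|dz\|_x$, by Lemma \ref{lem:kahler} and (A3). Over an extension of $F$, the points $x$ and $p(x)$ have rational lifts that are $\varepsilon$-close. Since $M\varepsilon<\kappa\leq|g^{(1)}(x)|$, property (B1) gives $|g^{(2)}(p(x))|=|g^{(1)}(x)|$. Hence
$$\|\omega^{(2)}\|_{p(x)}=\|\omega^{(1)}\|_x=\max\|\omega^{(1)}\|.$$
In particular $\max\|\omega^{(2)}\|\geq\max\|\omega^{(1)}\|$. By symmetry, the maxima are equal. Thus $p(x)\in\Sk(Y_2,\omega^{(2)})$, and the same argument applies to $q$.
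\end{proof}

\subsection{Removing the genericity condition}

\begin{theorem}\label{thm:general}
Let $S$ be a scheme of finite type over $\Z$, and let $X\subset\PP^r_S$ be a closed subscheme, smooth over $S$, with geometrically connected fibers of dimension $n\geq1$. Assume that every geometric fiber of characteristic zero has a good minimal model. Then there are integers $N,m>0$ with the following property. Let $K$ be a non-archimedean field with $|N|=1$, and let $T\to S$ be a morphism from a paracompact $K$-analytic space.
\begin{enumerate}
\item The essential skeleton of every geometric fiber of $X_T$ is the skeleton of a good minimal model, in the sense of \eqref{sss:minsk}. It is a compact polyhedron, and the union of the maximality loci of finitely many $m$-pluricanonical forms.
\item There is a strong deformation retraction of $X_T$ onto $\Sk(X_T/T)$ over $T$.
\item The set $\Sk(X_T/T)$ is closed in $X_T$, and its projection to $T$ is proper and open.
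\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $S$ and $T$ are reduced. By noetherian induction, finitely many locally closed subschemes $U$ as in \eqref{sss:spread} cover $S_\Q$. They cover $S$ after we invert a suitable integer $N$, which we take divisible by all the integers attached to them. Let $m$ be a common multiple of the degrees of their forms $\theta_j$. Then (1) follows from Theorem \ref{thm:ess}.

Plurigenera are locally constant in smooth projective families in characteristic zero \cite{Siu}. So the direct image of $\omega_{X/S}^{\otimes m}$ is locally free and commutes with base change over $S_\Q$. After enlarging $N$, this holds over $S$, and (A3) holds as well. The assumptions of \eqref{sss:hyp} are now satisfied Zariski locally on $S$.

We first prove (2) near a point $t_0\in T$. Write $s_1$ for the given morphism, and choose one of the subschemes $U$ containing the image of $t_0$. After shrinking, $T$ is a compact neighbourhood of $t_0$, the scheme $S$ is affine and satisfies \eqref{sss:hyp}, and $U$ is closed in $S$ and has an \'etale morphism to an affine space $\A^d_{\Z}$. Extend this morphism to $S$. Then $T\times_{\A^d}U\to T$ is \'etale, and $s_1$ gives it an $\cH(t_0)$-rational point above $t_0$. By \cite[3.4.1]{Be93}, it has a section through this point over a neighbourhood of $t_0$. We obtain a morphism $s_2:T\to U$ that agrees with $s_1$ at $t_0$.

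Take $p$ and $q$ from Theorem \ref{thm:nearby}. The image of $p$ lies in the open subset $\cX^\circ_T$ of $X_2$. By Theorems \ref{thm:generic} and \ref{thm:ess}, this subset has a strong deformation retraction $G_\lambda$ onto $\Sk(X_2/T)$ over $T$. Follow the homotopy from the identity to $q\circ p$ by the homotopy $q\circ G_\lambda\circ p$. The result fixes $\Sk(X_1/T)$ pointwise and ends in $\Sk(X_1/T)$. This proves (2) near $t_0$.

Now choose a locally finite open cover $(T_k)$ of $T$, indexed by a totally ordered set, with strong deformation retractions $H^k_\lambda$ over $T_k$. Choose continuous functions $\chi_k:T\to[0,1]$, supported in $T_k$, such that $\max_k\chi_k=1$. Consider the map that sends a point $x$ above $t\in T_k$ to $H^k_{\lambda\chi_k(t)}(x)$, and is the identity elsewhere. It is continuous in $(\lambda,x)$. Let $H_\lambda$ be the composition of these maps in the given order; locally on $T$ it is a finite composition. Then $H_0$ is the identity, and $H_\lambda$ preserves the fibers and fixes the skeleton. For $\lambda=1$, one of the factors maps a given fiber into the skeleton, and the later factors do not move its image. This proves (2).

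Finally, $\Sk(X_T/T)$ is the fixed locus of $H_1$. So it is closed, and hence proper over $T$. An open subset $O$ of the skeleton has the same image in $T$ as $H_1^{-1}(O)$. This image is open because $X_T\to T$ is smooth.
\end{proof}

\sss By a \emph{smooth family} $X\subset\PP^r_T$ we mean a closed analytic subspace, smooth over $T$, with geometrically connected fibers of positive dimension. By relative GAGA, it is algebraic over each affinoid domain of $T$. It is therefore pulled back from the Hilbert scheme of $\PP^r_\Z$.

\begin{theorem}\label{thm:main}
For every $r$ and every polynomial $h$, there are integers $N,m>0$ with the following property. Let $K$ be a non-archimedean field whose residue characteristic is zero or does not divide $N$. Let $T$ be a paracompact $K$-analytic space, and let $X\subset\PP^r_T$ be a smooth family whose fibers have Hilbert polynomial $h$ and non-negative Kodaira dimension. Then $X\to T$ satisfies conclusions (1)--(3) of Theorem \ref{thm:general}. In particular, $\Sk(X/T)$ is a strong deformation retract of $X$ over $T$.
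\end{theorem}
\begin{proof}
Let $S_0$ be the open subscheme of the Hilbert scheme over $\Z$ that parametrizes smooth, geometrically connected subschemes of $\PP^r$ with Hilbert polynomial $h$. Free rational curves deform in smooth families \cite[II.3]{Ko}, so the locus where the geometric fiber contains one is open. Let $S\subset S_0$ be its complement, with the reduced structure.

A variety with a free rational curve has no non-zero pluricanonical forms \cite[IV.1]{Ko}. So the classifying morphism of $T_{\mathrm{red}}$ factors through $S$. The geometric fibers over $S_\Q$ are not uniruled, and hence have pseudo-effective canonical divisor \cite[0.3]{BDPP}. A smooth projective variety of characteristic zero with pseudo-effective canonical divisor has a good minimal model (\cite{OAI}, \cite[1.1]{HJL}). Thus Theorem \ref{thm:general} applies to the universal family over $S$.
\end{proof}

\end{document}
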